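\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cl}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\longleftrightarrow}

\begin{document}
\title[Hyperscaling for Bernoulli percolation]{Hyperscaling for Bernoulli percolation in dimensions at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the hyperscaling relation $2-\eta=d(\delta-1)/(\delta+1)$ for critical bond percolation on $\Z^d$ in every dimension $2\le d\le 6$. This was previously known only for $d=2$, or under unproved hypotheses on crossing probabilities. We assume only that $\eta$ exists, and deduce the existence of $\delta$ and of the fractal dimension. If the exponents are defined as summability thresholds, the relation holds with no assumption at all. For $d=3$ we also prove the one-arm relation $d\rho=\delta+1$, provided that $\eta\le 0$ as simulations indicate. The main step is a bound on the capacity of critical clusters, obtained from an exploration argument and entropic bounds.
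\end{abstract}
\maketitle

\section{Introduction}
Scaling theory predicts that the critical exponents of a statistical physics model are tied together by a few algebraic identities. Those in which the dimension appears explicitly are called \textit{hyperscaling relations} (see \cite[Chapter 9]{gri99}). They are expected to hold up to the \textit{upper-critical dimension}, which for percolation should be $d_c=6$, and to fail above it, where the exponents no longer change with the dimension. For percolation in dimensions $3\le d\le 6$ they have been known only as one-sided inequalities.

\smallskip
In this paper we study these relations for \textit{Bernoulli bond percolation}. Fix integers $d\ge2$ and $R\ge1$, and join $x,y\in\Z^d$ by an edge, written $x\sim y$, if $0<\|x-y\|_1\le R$. The case $R=1$ is the nearest-neighbour lattice, and large $R$ gives the spread-out lattices. Under $\P_p$ each edge $e$ is independently open ($\omega(e)=1$) with probability $p$, and $p_c\in(0,1)$ is the critical parameter. We write $\Cl_x$ for the open cluster of $x$, $\Cl=\Cl_0$, $|x|=\|x\|_\infty$ and $\Lambda_r=\{x\in\Z^d:|x|\le r\}$. Constants $c,C>0$ may change from line to line, and depend only on $d$ and $R$ unless we say otherwise.

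\subsection{Critical exponents}
For a finite non-empty $S\subset\Z^d$ let $Z_S=\max_x|\Cl_x\cap S|$ and $z(S)=\E_{p_c}[Z_S]$. The exponents $\eta$, $\delta$, $d_f$ and $\rho$ are defined, when they exist, by
\begin{align*}
\tau(x)&:=\P_{p_c}[0\lr x]=|x|^{-(d-2+\eta)+o(1)}, & \zeta(n)&:=\P_{p_c}[|\Cl|\ge n]=n^{-1/\delta+o(1)},\\
z(\Lambda_r)&=r^{d_f+o(1)}, & \pi(r)&:=\P_{p_c}[\Cl\not\subset\Lambda_r]=r^{-1/\rho+o(1)},
\end{align*}
as $|x|,n,r\to\infty$. We allow $\delta$ and $\rho$ to be infinite. The hyperscaling relations between these exponents, conjectured for $d\le6$, are
\begin{equation}\label{e:hs}
2-\eta=d\,\frac{\delta-1}{\delta+1}\ ,\quad d_f=\frac{d\delta}{\delta+1}\quad\text{and}\quad \delta+1=d\rho .
\end{equation}

In the plane these go back to Kesten \cite{kes87}, whose proof rests on Russo--Seymour--Welsh theory. Borgs, Chayes, Kesten and Spencer \cite{bcks99} derived hyperscaling in general dimension from the existence of a one-arm exponent and the hypothesis that critical crossing probabilities are bounded away from $1$. That hypothesis has not been verified for any $d\ge3$. Without it, each relation in \eqref{e:hs} is known with `$\le$' in place of `$=$', in every dimension \cite{tas87,bcks99,hut21}; see also \cite{cc87}. Hutchcroft \cite{hut25} has established hyperscaling for long-range percolation in its effectively long-range, low-dimensional regime, by a renormalisation argument that uses the long edges.

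\smallskip
If $d>6$ and $R$ is large, or if $d\ge11$ and $R=1$, then $\eta=0$ and $\delta=2$ \cite{ba91,hhs03,fh17}. In these cases the first relation in \eqref{e:hs} is false.

\subsection{Main results}
We prove the first two relations in \eqref{e:hs} in the whole conjectured range of dimensions, and the third in a smaller range.

\begin{theorem}[Hyperscaling]\label{t:hs}
Suppose that $\eta$ exists.
\begin{enumerate}[(i)]
\item If $d\le6$, then $\delta$ and $d_f$ exist and
\[ 2-\eta=d\,\frac{\delta-1}{\delta+1}\quad\text{and}\quad d_f=\frac{d\delta}{\delta+1}=\frac{d+2-\eta}{2}. \]
\item In every dimension $\delta$ exists, and $\delta=\max\big\{2,\frac{d+2-\eta}{d-2+\eta}\big\}$.
\item If $d-2+\eta\le1$, then $\rho$ exists and $d\rho=\delta+1$.
\end{enumerate}
\end{theorem}

In particular, on sufficiently spread-out lattices for which $\eta$ exists, the first relation in \eqref{e:hs} holds if and only if $d\le6$. For $d=3$ the hypothesis in (iii) reads $\eta\le0$. Simulations give $d_f\approx2.523$ \cite{xwld14}, which corresponds to $\eta\approx-0.046$.

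\smallskip
The existence of $\eta$ is an open problem for $3\le d\le6$. It is not needed for the quantitative bounds behind Theorem \ref{t:hs}, which we state next, nor for the version of the relation in Section~\ref{s:other}.

\begin{theorem}[Bounds on the critical cluster volume]\label{t:vol}
For all $n\ge2$ and $s\in[1/n,1]$,
\begin{equation}\label{e:vol1}
\P_{p_c}[n\le|\Cl|\le2n]^2\le C(\log n)^7\Big(s+\frac1n\sum_{x:\,\tau(x)\ge s}\tau(x)^{3/2}\Big).
\end{equation}
If $q\ge3/2$ and $\sum_x\tau(x)^q<\infty$, then there is a $C=C(d,R,q)$ such that, for all $n\ge2$,
\begin{equation}\label{e:vol2}
\zeta(n)\le C(\log n)^{7/2}\,n^{-1/(2q-1)} .
\end{equation}
\end{theorem}

\begin{theorem}[Bound on the one-arm probability]\label{t:arm}
Suppose there are $c_0>0$ and $a\in(0,1]$ such that $\tau(x)\le c_0|x|^{-a}$ for all $x\ne0$. Then there is a $C=C(d,R,c_0,a)$ such that, for all $r\ge2$,
\[ \pi(r)\le C(\log r)^3\,r^{-a/2}. \]
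\end{theorem}

The restriction $d\le6$ enters only through the following fact.

\begin{proposition}\label{p:dim}
If $d\le6$, then $\sum_x\tau(x)^q=\infty$ for every $q<3/2$.
\end{proposition}

In the setting of Theorem \ref{t:hs}(iii) we also confirm the geometric picture behind hyperscaling, namely that a box meets few macroscopic clusters.

\begin{corollary}\label{c:span}
Suppose that $\eta$ exists and $0<d-2+\eta\le1$. Then at $p_c$ the expected number of clusters of diameter at least $r$ that meet $\Lambda_r$ is at most $r^{o(1)}$.
\end{corollary}

\begin{remark}
Barsky and Aizenman \cite{ba91} showed that $\delta=2$ under the triangle condition, which covers the case $2-\eta<d/3$ of Theorem \ref{t:hs}(ii), and Hutchcroft \cite{hut22} treated slowly diverging triangle diagrams. Away from this regime, bounds on $\tau$ have been converted into bounds on $\zeta$ or $\pi$ through two-arm estimates \cite{akn87,cer15,hut21}, at the cost of a polynomial factor. The point of Theorems \ref{t:vol} and \ref{t:arm} is that they lose only logarithms.

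Our results concern the model at $p_c$. The near-critical relation $d\nu=\gamma+2\beta$ would follow from Theorem \ref{t:hs}(i) and the dimension-free scaling relations $\gamma=\nu(2-\eta)=\beta(\delta-1)$, but we do not prove the latter.
\end{remark}

We end this subsection by deducing Theorem \ref{t:hs}. Let $m(t)=\E_{p_c}[\min\{|\Cl|,t\}]$, so that $m(n)=\sum_{k=1}^n\zeta(k)$ for integer $n$. We need three known inequalities, valid for all $n\ge1$, finite non-empty $S$ and $x\in\Z^d$:
\begin{gather}
m(n)\ge c\sqrt n, \label{e:ab}\\
z(S)^2\le\sum_{y,y'\in S}\tau(y-y'), \label{e:second}\\
\sum_{y\in S}\tau(x-y)\le C\log(2|S|)\,m(z(S)). \label{e:conv}
\end{gather}
The first follows from the mean-field bound $\E_{p_c}[1-e^{-|\Cl|/n}]\ge cn^{-1/2}$ of \cite{ab87}. The second holds because $Z_S^2$ is at most the number of connected ordered pairs in $S$. The third is a weak form of an inequality in \cite{hut21}, and we recall its proof in Section \ref{s:entropic}.

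\begin{proof}[Proof of Theorem \ref{t:hs} assuming Theorems \ref{t:vol} and \ref{t:arm} and Proposition \ref{p:dim}]
Let $a=d-2+\eta$. Since $\tau\le1$ and $\sum_x\tau(x)=\infty$, we have $a\in[0,d]$. Set $\kappa_0=a/(2d-a)$ and $\kappa=\min\{1/2,\kappa_0\}$, so that (ii) asserts $\zeta(n)=n^{-\kappa+o(1)}$. If $a>0$ then $\sum_x\tau(x)^q<\infty$ for all $q>d/a$, and \eqref{e:vol2} gives
\begin{equation}\label{e:upper}
\zeta(n)\le n^{-\kappa+o(1)}\quad\text{and hence}\quad m(n)\le n^{1-\kappa+o(1)} .
\end{equation}
If $a=0$ then \eqref{e:upper} is trivial.

We claim that $m(n)=n^{1-\kappa+o(1)}$. If $\kappa_0>1/2$ this follows from \eqref{e:ab}. If $\kappa_0\le1/2$, apply \eqref{e:second} and \eqref{e:conv} to $S=\Lambda_r$ to get
\begin{equation}\label{e:box}
z(\Lambda_r)\le r^{d-a/2+o(1)}\quad\text{and}\quad m(z(\Lambda_r))\ge r^{d-a-o(1)} .
\end{equation}
Since $m$ is increasing and $d-a=(1-\kappa_0)(d-a/2)$, the claim follows. Now let $\eps>0$ and $N=\lceil n^{1+\eps}\rceil$. Then $N\zeta(n)\ge m(N)-m(n)=N^{1-\kappa+o(1)}$, so $\zeta(n)\ge n^{-\kappa(1+\eps)-o(1)}$. As $\eps$ is arbitrary, this proves (ii).

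If $d\le6$ then Proposition \ref{p:dim} gives $a\le2d/3$, that is, $\kappa_0\le1/2$. Hence $1/\delta=\kappa_0$, which is the first relation in (i). Inserting \eqref{e:upper} into the second bound of \eqref{e:box} gives $z(\Lambda_r)\ge r^{d-a/2-o(1)}$. Thus $d_f=d-a/2$, which completes (i).

For (iii), independence gives $\tau(x)\le\pi(r)^2$ when $|x|>2r+R$, so $\pi(r)\ge r^{-a/2-o(1)}$. The matching upper bound is trivial if $a=0$. Otherwise it follows from Theorem \ref{t:arm}, applied with each exponent in $(0,a)$. Hence $\rho=2/a$. Since $a\le1<2d/3$, part (ii) gives $\delta+1=2d/a=d\rho$.
\end{proof}

\subsection{Other definitions of the exponents}\label{s:other}
The exponents can be defined so that they always exist. Let
\[ q_c=\inf\Big\{q>0:\sum_x\tau(x)^q<\infty\Big\}\quad\text{and}\quad\bar\delta=\inf\big\{u>0:\E_{p_c}[|\Cl|^{1/u}]<\infty\big\}, \]
with $\inf\emptyset=\infty$, and define $\bar\eta$ by $d-2+\bar\eta=d/q_c$. Then $\bar\eta=\eta$ if $\eta$ exists, and $\bar\delta=\delta$ if $\delta$ exists.

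\begin{theorem}[Unconditional hyperscaling]\label{t:uncond}
In every dimension $\bar\delta=\max\{2,2q_c-1\}$. If $d\le6$ then $\bar\delta=2q_c-1$, that is,
\[ 2-\bar\eta=d\,\frac{\bar\delta-1}{\bar\delta+1}. \]
\end{theorem}

\begin{proof}[Proof assuming Theorem \ref{t:vol} and Proposition \ref{p:dim}]
By \eqref{e:ab} and \eqref{e:vol2} we have $2\le\bar\delta\le\max\{2,2q_c-1\}$. If $u>\bar\delta$ then $m(t)=O(t^{1-1/u})$. Combining \eqref{e:second} and \eqref{e:conv} then gives $z(S)\le|S|^{u/(u+1)+o(1)}$, uniformly as $|S|\to\infty$. By \eqref{e:conv} again,
\[ \sum_{y\in S}\tau(y)\le|S|^{1-2/(u+1)+o(1)}. \]
So the $k$-th largest value of $\tau$ is at most $k^{-2/(u+1)+o(1)}$, and $2q_c-1\le u$. This proves the first statement. The second follows since $q_c\ge3/2$ for $d\le6$.
\end{proof}

\subsection{About the proof}
Explore $\Cl$ one edge at a time. For each vertex $x$, follow the conditional probability that $x$ lies in a cluster of size at least $n$ \textit{other than} $\Cl$. This martingale typically starts near $\zeta(n)$, and it ends at $0$ if $x\in\Cl$. The event $\{x\in\Cl\}$ has only a logarithmic entropy cost, so for every $x\in\Cl$ the martingale has quadratic variation at least about $\zeta(n)^2$.

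On the other hand, at a given step all these martingales move for the same reason: the revealed edge may attach one large cluster to $\Cl$. This cannot be too likely if $|\Cl|\le2n$, and the two-point function limits how many vertices one cluster can affect. Comparing the two estimates shows that a cluster of size at most $2n$ has capacity, for the kernel $\tau$, at most about $\zeta(n)^{-2}$. Theorems \ref{t:vol} and \ref{t:arm} follow because clusters of large volume or diameter have large capacity. Proposition \ref{p:dim} comes from the same kind of martingale, applied to clusters in a half-space.

\smallskip
Our starting point is the work of Dewan and Muirhead \cite{dm23,dm21}, who combined exploration with relative entropy to prove exponent inequalities, including the mean-field bounds for Poisson-Boolean percolation; see also \cite{hut22}. There the entropy measures the cost of changing the parameter, whereas here it measures the cost of conditioning at a fixed parameter. The other main input is Hutchcroft's universal tightness theorem \cite{hut21}. Fluctuation arguments for clusters go back to \cite{akn87}. For the metric graph Gaussian free field there is an exact identity between capacity and the quadratic variation of an exploration martingale \cite{dw20}, and Proposition \ref{p:cap} can be seen as a one-sided analogue. Half-space quantities and reversed Simon--Lieb inequalities, which are related to Section \ref{s:half}, have been used for $d>6$ in \cite{dp24,ps26}.

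\section{The entropic bounds}\label{s:entropic}
In this section we set up the exploration and prove two entropic bounds, one for martingales and one for cluster sizes. Throughout, $0<p\le p_c$. For a probability measure $\Q\ll\P_p$ let $D_{KL}(\Q\|\P_p)=\E_\Q[\log(d\Q/d\P_p)]$. By Jensen's inequality, every bounded $X$ satisfies
\begin{equation}\label{e:gibbs}
\E_\Q[X]\le D_{KL}(\Q\|\P_p)+\log\E_p[e^X].
\end{equation}

\subsection{The exploration}
Fix an enumeration of the edges and set $A_0=\{0\}$. At step $t\ge1$, let $e_t$ be the first unrevealed edge with exactly one endpoint in $A_{t-1}$, and let $v_t$ be its other endpoint. Reveal $e_t$. Set $A_t=A_{t-1}\cup\{v_t\}$ if it is open, and $A_t=A_{t-1}$ if not. Stop when there is no such edge, and let $T\le\infty$ be the number of steps taken. If $\Cl$ is finite then $A_T=\Cl$ and $T\le C|\Cl|$.

Let $\F_t$ be generated by the first $\min\{t,T\}$ steps. The event $\{t\le T\}$ and the pair $(e_t,v_t)$ are $\F_{t-1}$-measurable, and given $\F_{t-1}$ the unrevealed edges are independent with parameter $p$. Put $\xi_t=\omega(e_t)-p$ for $t\le T$, and $\xi_t=0$ for $t>T$. Write $\omega^e$ and $\omega_e$ for $\omega$ with $e$ made open and closed respectively. For integrable $F$, on $\{t\le T\}$,
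\begin{equation}\label{e:incr}
\E_p[F|\F_t]-\E_p[F|\F_{t-1}]=\xi_t\,\E_p[F(\omega^{e_t})-F(\omega_{e_t})\,|\,\F_{t-1}].
\end{equation}

For $1\le t\le T$, let $K_t$ be the cluster of $v_t$ in $\omega_{e_t}$. Let $\omega'_t$ be obtained from $\omega$ by independently resampling $e_1,\dots,e_{t-1}$. Given $\F_{t-1}$, the configuration $\omega'_t$ has law $\P_p$.

\begin{lemma}\label{l:loss}
Let $x\in\Z^d$, let $g\ge0$ be an integrable function of the cluster of $x$ (viewed as a graph), and let $U_t=\E_p[g\id_{x\notin\Cl}\,|\,\F_t]$. Then for $1\le t\le T$,
\[ U_t-U_{t-1}=-\xi_t\,\E_p\big[g(\omega_{e_t})\id_{x\in K_t,\,0\notin K_t}\,\big|\,\F_{t-1}\big]. \]
Moreover, if $0\notin K_t$ then every open edge of $K_t$ is open in $\omega'_t$.
\end{lemma}

\begin{proof}
We have $\Cl(\omega^{e_t})=\Cl(\omega_{e_t})\cup K_t$. If $x$ is outside this set, its cluster does not depend on the state of $e_t$. So opening $e_t$ changes $g\id_{x\notin\Cl}$ only if $x\in K_t$ and $0\notin K_t$, and then it changes from $g(\omega_{e_t})$ to $0$. Now apply \eqref{e:incr}. For the last claim, if $0\notin K_t$ then $K_t$ is disjoint from $A_{t-1}$, whereas each of $e_1,\dots,e_{t-1}$ has an endpoint in $A_{t-1}$.
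\end{proof}

\subsection{The bound for martingales}

\begin{lemma}\label{l:mart}
Let $D_t\in[0,1]$ be $\F_{t-1}$-measurable for $t\ge1$, with $D_t=0$ for $t>T$. Then for all $u,v>0$,
\begin{equation}\label{e:azuma}
\P_p\Big[T<\infty,\ \sum_t\xi_tD_t\ge u,\ \sum_tD_t^2\le v\Big]\le e^{-2u^2/v}.
\end{equation}
If $D_{KL}(\Q\|\P_p)$ and $\E_\Q[T]$ are finite, then
\begin{equation}\label{e:drift}
\E_\Q\Big[\sum_t\xi_tD_t\Big]\le\Big(D_{KL}(\Q\|\P_p)\,\E_\Q\Big[\sum_tD_t^2\Big]\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda>0$ let $X_N=\sum_{t\le N}(\lambda\xi_tD_t-\lambda^2D_t^2/8)$. By Hoeffding's lemma, $e^{X_N}$ is a supermartingale started from $1$. The maximal inequality with $\lambda=4u/v$ gives \eqref{e:azuma}. By \eqref{e:gibbs}, $\E_\Q[X_N]\le D_{KL}(\Q\|\P_p)$. Letting $N\to\infty$ by dominated convergence and optimising over $\lambda$ gives \eqref{e:drift}.
\end{proof}

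\subsection{The bound for cluster sizes}
We use the following result.

\begin{proposition}[Universal tightness {\cite[Theorem 2.2]{hut21}}]\label{p:ut}
Let $S$ be finite and non-empty, and let $M$ be the least integer with $\P_p[Z_S\ge M]\le1/e$. Then $\P_p[Z_S\ge tM]\le e^{-t/9}$ for all $t\ge1$.
\end{proposition}

\begin{lemma}\label{l:size}
For every finite non-empty $S$, every $t\ge4$ and every $\Q\ll\P_p$,
\begin{gather}
\P_p[Z_S\ge tz(S)]\le e^{-t/36}, \label{e:tail}\\
\E_\Q[Z_S]\le C\big(1+D_{KL}(\Q\|\P_p)\big)z(S). \label{e:size}
\end{gather}
\end{lemma}

\begin{proof}
By monotonicity it suffices to prove \eqref{e:tail} at $p_c$. There Markov's inequality and $z(S)\ge1$ give $M\le\lceil ez(S)\rceil\le4z(S)$, so \eqref{e:tail} follows from Proposition \ref{p:ut}. Hence $X=Z_S/(72z(S))$ satisfies $\E_p[e^X]\le C$, and \eqref{e:gibbs} gives \eqref{e:size}.
\end{proof}

\begin{proof}[Proof of \eqref{e:conv}]
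Let $t=36\log(2|S|)$. We have
\[ |\Cl_x\cap S|\le\min\{|\Cl_x|,tz(S)\}+|S|\id_{Z_S\ge tz(S)}. \]
By \eqref{e:tail} the expectation at $p_c$ is at most $t\,m(z(S))+1$. This suffices because $m(z(S))\ge1$.
\end{proof}

\section{Capacity comparison}\label{s:cap}
In this section we compare the capacity of a critical cluster with the tail of the volume. For finite non-empty $\Gamma,K\subset\Z^d$ define
\[ \|\Gamma\|=\max_{x\in\Gamma}\sum_{y\in\Gamma}\tau(x-y)\quad\text{and}\quad\Cp(K)=\max_{\emptyset\ne\Gamma\subset K}\frac{|\Gamma|}{\|\Gamma\|}. \]

\begin{proposition}[Capacity bound]\label{p:cap}
There is a $C_0=C_0(d,R)$ such that, for all $n\ge1$ and $\ell\ge\log(3n)$,
\[ \P_{p_c}\big[\,|\Cl|\le2n\ \text{ and }\ \Cp(\Cl)\ge C_0\ell^5\zeta(n)^{-2}\,\big]\le e^{-\ell}. \]
\end{proposition}

For the rest of the section we fix $n$ and $\ell$, and drop the subscript $p=p_c$. Note that $\ell\ge1$. For $1\le t\le T$ define
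\[ F_t=\{0\notin K_t,\ |K_t|\ge n\},\quad b_t=\P[F_t\,|\,\F_{t-1}],\quad D_t(x)=\P[F_t,\ x\in K_t\,|\,\F_{t-1}]. \]
Thus $b_t$ is the conditional probability that opening $e_t$ would attach a new cluster of size at least $n$. For $t=0$ we use the same formulas for $b_0$ and $D_0(x)$, with $K_0=\Cl$, $F_0=\{|\Cl|\ge n\}$, $\omega'_0=\omega$ and $\F_{-1}$ trivial. For $t>T$ we set $b_t=D_t(x)=0$. We will bound $\sum_{x\in\Gamma}\sum_{t\ge0}D_t(x)^2$ from both sides, for $\Gamma\subset\Cl$.

\subsection{From the vertices of the cluster to the quadratic variation}

\begin{lemma}\label{l:lower}
There is a $c_1>0$ such that
\[ \P\Big[|\Cl|\le2n\ \text{ and }\ \sum_{t\ge0}D_t(x)^2\le c_1\zeta(n)^2/\ell\ \text{ for some }x\in\Cl\Big]\le\tfrac12e^{-\ell}. \]
\end{lemma}

\begin{proof}
Fix $x$ and apply Lemma \ref{l:loss} with $g=\id_{|\Cl_x|\ge n}$. Then $U_0=\zeta(n)-D_0(x)$ and $U_t-U_{t-1}=-\xi_tD_t(x)$. If $\Cl$ is finite and contains $x$ then $U_T=0$, and so
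\begin{equation}\label{e:identity}
\zeta(n)=D_0(x)+\sum_{t\ge1}\xi_tD_t(x).
\end{equation}
Suppose in addition that $\sum_{t\ge0}D_t(x)^2\le c_1\zeta(n)^2/\ell$, where $c_1\le1/4$. Then $D_0(x)\le\zeta(n)/2$, so the sum in \eqref{e:identity} is at least $\zeta(n)/2$. By \eqref{e:azuma}, all of this happens with probability at most $e^{-\ell/(2c_1)}$. If $|\Cl|\le2n$ then $\Cl\subset\Lambda_{2Rn}$, and $|\Lambda_{2Rn}|\le e^{C\ell}$. A union bound over $x\in\Lambda_{2Rn}$ proves the lemma for small enough $c_1$.
\end{proof}

\subsection{From the quadratic variation to the attachment probabilities}

\begin{lemma}\label{l:profile}
Almost surely, for all $t\ge0$ and all finite non-empty $\Gamma\subset\Z^d$,
\[ \sum_{x\in\Gamma}D_t(x)^2\le C\,b_t^2\log^2(e/b_t)\,\log(2|\Gamma|)\,\|\Gamma\|, \]
where the right-hand side is $0$ if $b_t=0$.
\end{lemma}

\begin{proof}
Condition on $\F_{t-1}$, and assume $b_t>0$. Let $\Q$ be the law of $\omega'_t$ conditioned further on $F_t$. Its density with respect to $\P$ is at most $1/b_t$, so $D_{KL}(\Q\|\P)\le\log(1/b_t)$. Let $S\subset\Gamma$ be non-empty. On $F_t$ we have $|K_t\cap S|\le Z_S(\omega'_t)$, by Lemma \ref{l:loss} if $t\ge1$ and trivially if $t=0$. Hence, by \eqref{e:size} and \eqref{e:second},
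\[ \sum_{x\in S}D_t(x)\le b_t\,\E_\Q[Z_S]\le Cb_t\log(e/b_t)\sqrt{|S|\,\|\Gamma\|}. \]
Take $S$ to be the $k$ points of $\Gamma$ at which $D_t$ is largest. This shows that the $k$-th largest value of $D_t$ on $\Gamma$ is at most $Cb_t\log(e/b_t)\sqrt{\|\Gamma\|/k}$. Square and sum over $k\le|\Gamma|$.
\end{proof}

Since the lemma holds for all $\Gamma$ simultaneously, it may be applied to a set $\Gamma$ that depends on the whole configuration. It remains to show that a small cluster has had few chances to attach a large one.

\begin{lemma}\label{l:upper}
There is a $C_1>0$ such that
\[ \P\Big[|\Cl|\le2n\ \text{ and }\ \sum_{t\ge0}b_t^2\ge C_1\ell\Big]\le\tfrac12e^{-\ell}. \]
\end{lemma}

\begin{proof}
Let $Y_t=\E[e^{-|\Cl|/n}\,|\,\F_t]$. This is positive, since with positive conditional probability all edges leaving $A_t$ are closed. For $1\le t\le T$ write $\Cl'=\Cl(\omega_{e_t})$. By \eqref{e:incr} we have $Y_t=Y_{t-1}(1-\xi_tr_t)$, where
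\[ r_t=Y_{t-1}^{-1}\,\E\big[e^{-|\Cl'|/n}\big(1-e^{-|K_t|/n}\big)\id_{0\notin K_t}\,\big|\,\F_{t-1}\big]. \]
Condition on $\F_{t-1}$ and on $K_t$, and suppose $0\notin K_t$. The edges with no endpoint in $K_t$ keep the law that they have given $\F_{t-1}$, and $\Cl'$ is the cluster of the origin formed by these edges. So $\Cl'$ is stochastically dominated by $\Cl$ under $\P[\,\cdot\,|\F_{t-1}]$, and the conditional mean of $e^{-|\Cl'|/n}$ is at least $Y_{t-1}$. Therefore
\[ r_t\ge(1-e^{-1})\,b_t . \]
Also $r_t<1/(1-p)$, because $Y_t>0$ when $e_t$ is open. For $-1\le u\le1/(1-p)$ we have $\sqrt{1+u}\le1+u/2-cu^2$. Hence, for some $c_2>0$,
\[ \E\big[\sqrt{1-\xi_tr_t}\,\big|\,\F_{t-1}\big]\le1-cp(1-p)r_t^2\le e^{-c_2b_t^2}. \]
It follows that $Y_t^{1/2}\exp(c_2\sum_{1\le j\le t}b_j^2)$ is a non-negative supermartingale with initial value at most $1$. On $\{|\Cl|\le2n\}$ we have $Y_T^{1/2}\ge1/e$. Since $b_0\le1$, the maximal inequality bounds the probability in the lemma by $\exp(1-c_2(C_1\ell-1))$. This is at most $e^{-\ell}/2$ for large $C_1$.
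\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cap}]
Suppose that $|\Cl|\le2n$ and that neither of the events in Lemmas \ref{l:lower} and \ref{l:upper} occurs. Treating $b\ge1/n$ and $b<1/n$ separately, we see that $b^2\log^2(e/b)\le\ell^2b^2+C/n$ for $b\in(0,1]$. As $T\le Cn$, this gives $\sum_{t\ge0}b_t^2\log^2(e/b_t)\le C\ell^3$. Let $\Gamma\subset\Cl$ be non-empty. Then $\log(2|\Gamma|)\le2\ell$, and Lemma \ref{l:profile} yields
\[ |\Gamma|\,\frac{c_1\zeta(n)^2}{\ell}\le\sum_{t\ge0}\sum_{x\in\Gamma}D_t(x)^2\le C\ell^4\|\Gamma\|. \]
Thus $\Cp(\Cl)<C_0\ell^5\zeta(n)^{-2}$ for a suitable $C_0$.
\end{proof}

\section{Half-space comparison}\label{s:half}
In this section we prove the estimate behind Proposition \ref{p:dim}, by comparing the susceptibility of $\Z^d$ with that of a half-space. We assume throughout that
\begin{equation}\label{a:q}
\sum_x\tau(x)^q<\infty\quad\text{for some }q\in(1,3/2),
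\end{equation}
and allow constants to depend on $q$. By H\"older's inequality and \eqref{e:second},
\begin{equation}\label{e:holder}
\sum_{y\in S}\tau(x-y)\le C|S|^{1-1/q}\quad\text{and}\quad z(S)\le C|S|^{1-1/(2q)} .
\end{equation}

Let $p\in[p_c/2,p_c)$ and $\chi=\E_p[|\Cl|]$. We use the classical facts that $\chi<\infty$ \cite{ab87}, that $\chi\to\infty$ as $p\uparrow p_c$, and that $\E_p[|\Cl|^2]\le\chi^3$ \cite{an84}. Following \cite{dt16}, define
\[ \varphi_k=p\sum_{x\in\Lambda_k}\ \sum_{y\notin\Lambda_k,\,y\sim x}\P_p[0\stackrel{\Lambda_k}{\lr}x]\quad\text{and}\quad L=\min\{k\ge1:\varphi_k\le1/2\}, \]
where the superscript means that the open path stays in $\Lambda_k$. Since $\chi<\infty$ we have $\varphi_k\to0$, so $L$ is finite. Splitting an open path at its first exit from $\Lambda_L$ and applying the BK inequality gives $\chi\le\sum_{x\in\Lambda_L}\tau(x)+\varphi_L\chi$. Hence
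\begin{equation}\label{e:chi}
\chi\le CL^{d(1-1/q)},
\end{equation}
and in particular $L\to\infty$ as $p\uparrow p_c$.

\begin{proposition}\label{p:half}
Assume \eqref{a:q}. Then $L^2\le(\log L)^C\chi$ for all $p<p_c$ close enough to $p_c$.
\end{proposition}

Let $\HH=\{x\in\Z^d:x_1\ge0\}$. For $y$ with $y_1=0$, let $\mathcal H_y$ be the set of vertices connected to $y$ within $\HH$, and let $f_y=|\mathcal H_y|$. Define
\[ h=\E_p[f_0]\ge1\quad\text{and}\quad G(y)=\E_p[f_0f_y\id_{y\notin\Cl}]. \]
Let $\mathbf u_1,\mathbf u_2$ be the first two coordinate vectors. For $N\ge1$ put $W_N=\{2k\mathbf u_2:1\le k\le N\}$, and let $B_N$ be the set of edges that have both endpoints in $\Lambda_{4N}$ and at least one endpoint outside $\HH$.

\subsection{From two separate clusters to the susceptibility}

\begin{lemma}\label{l:face}
We have $h\ge cL$. Moreover, if $N<L$ and $y\in W_N$, then with probability at least $cN^{-4d}$ the vertices $0$ and $y$ are joined by open edges of $B_N$.
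\end{lemma}

\begin{proof}
Let $1\le k<L$. Since $\varphi_k>1/2$, symmetry shows that the expected number of $x\in\Lambda_k$ with $x_1>k-R$ that are connected to $0$ in $\Lambda_k$ is at least $c$. Each such $x$ is equal or adjacent to $(k,x_2,\dots,x_d)$, so the Harris--FKG inequality gives
\begin{equation}\label{e:face}
\sum_{x\in\Lambda_k:\,x_1=k}\P_p[0\stackrel{\Lambda_k}{\lr}x]\ge c .
\end{equation}
The same holds for the other faces of $\Lambda_k$. If $x\in\Lambda_k$ and $x_1=-k$ then $\Lambda_k-x\subset\HH$, and so $\P_p[0\stackrel{\Lambda_k}{\lr}x]\le\P_p[-x\in\mathcal H_0]$. Summing over such $x$ and over $k<L$, and using $h\ge1$, gives $h\ge cL$.

Now let $y=2k\mathbf u_2\in W_N$. By \eqref{e:face}, some point of the face $\{x_2=k\}$ of $\Lambda_k$ is connected to $0$ in $\Lambda_k$ with probability at least $cN^{-d}$. By reflection in this face and Harris--FKG, $0$ is connected to $y$ in $\Lambda_k\cup(y+\Lambda_k)$ with probability at least $cN^{-2d}$. Likewise, some $w$ with $w_1=N$ is connected to $0$ in $\Lambda_N$ with probability at least $cN^{-d}$. Put $o=-\mathbf u_1-w$ and consider the chain
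\[ 0\sim-\mathbf u_1\lr o\lr o+y\lr y-\mathbf u_1\sim y . \]
Here the two end edges are required to be open, and the three connections are translates of those just described. These connections take place in $(o+\Lambda_N)\cup(o+y+\Lambda_N)\subset\Lambda_{4N}\setminus\HH$. The Harris--FKG inequality completes the proof.
\end{proof}

\begin{lemma}\label{l:glue}
If $N<L$ and $y\in W_N$, then $G(y)\le CN^{5d}\chi$.
\end{lemma}

\begin{proof}
For $w,x,x'\in\Z^d$, let $E_w(x,x')$ be the event that
\begin{enumerate}[(a)]
\item some open path from $x$ to $x'$ uses only edges that lie in $\HH+w$ or belong to $B_N+w$, and
\item every open path from $x$ to $x'$ uses an edge of $B_N+w$.
\end{enumerate}
Consider the event that $x\in\mathcal H_0$, $x'\in\mathcal H_y$, and no open path from $0$ to $y$ avoids $B_N$. It does not depend on the edges of $B_N$, and it contains $\{x\in\mathcal H_0,\,x'\in\mathcal H_y,\,y\notin\Cl\}$. Together with the event in Lemma \ref{l:face}, it implies $E_0(x,x')$. By translation invariance,
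\begin{equation}\label{e:mt}
cN^{-4d}G(y)\le\sum_{x,x'}\P_p[E_0(x,x')]=\sum_{x'}\E_p\Big[\sum_w\id_{E_w(0,x')}\Big].
\end{equation}
Suppose that $E_w(0,x')$ and $E_{w'}(0,x')$ both occur, with $w_1\le w'_1$. The path given by (a) for $w'$ contains an edge of $B_N+w$, by (b) for $w$. This edge does not lie in $\HH+w'$, so it belongs to $B_N+w'$, and thus $|w-w'|\le8N$. The sum over $w$ in \eqref{e:mt} is therefore at most $CN^d\id_{x'\in\Cl}$, which gives the result.
\end{proof}

\subsection{From two independent clusters to two separate clusters}

\begin{lemma}\label{l:avoid}
Let $\ell=1+3\log\chi$. There is a $C_2>0$ such that, if $N\ge C_2\ell^{C_2}$, then $G(y)\ge h^2/2$ for some $y\in W_N$.
\end{lemma}

\begin{proof}
Define $\Q$ by $d\Q/d\P_p=f_0/h$. Then $\E_\Q[T]\le C\chi^3<\infty$, and by Jensen's inequality
\[ D_{KL}(\Q\|\P_p)\le\log\big(\E_p[f_0^2]/h^2\big)\le3\log\chi\le\ell . \]
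Let $\sigma(x)=\Q[x\in\Cl]$. By \eqref{e:size} and \eqref{e:holder}, $\sum_{x\in S}\sigma(x)\le C\ell|S|^{1-1/(2q)}$ for every finite $S$. So the $k$-th largest value of $\sigma$ is at most $C\ell k^{-1/(2q)}$. Fixing $\alpha=q+3/2\in(2q,3)$, we get
\begin{equation}\label{e:sigma}
\|\sigma\|_\alpha\le C\ell .
\end{equation}

Let $y\in W_N$. Translation by $y$ preserves $\HH$, so $\E_p[f_y\id_{x\in\Cl_y}]=h\sigma(x-y)$ for all $x$. Apply Lemma \ref{l:loss} at the vertex $y$ with $g=f_y/h$. Then $U_0=1-\sigma(-y)$ and $U_t-U_{t-1}=-\xi_tD_t$, where, by the last claim of that lemma,
\[ 0\le D_t\le h^{-1}\,\E_p\big[f_y(\omega'_t)\id_{v_t\in\Cl_y(\omega'_t)}\,\big|\,\F_{t-1}\big]=\sigma(v_t-y). \]
Given $\F_T$, the variable $f_0$ depends only on edges with both endpoints in $\Cl$, while $f_y\id_{y\notin\Cl}$ depends only on edges with no endpoint in $\Cl$. They are thus conditionally independent, and $G(y)=h\,\E_p[f_0U_T]=h^2\,\E_\Q[U_T]$. Each step of the exploration reveals a different edge from a vertex of $\Cl$ to $v_t$, so
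\[ \E_\Q\Big[\sum_{t\le T}D_t^2\Big]\le I(y):=\sum_{w\sim0}\sum_x\sigma(x)\,\sigma(x+w-y)^2 . \]
Hence \eqref{e:drift} gives
\begin{equation}\label{e:deficit}
1-G(y)/h^2\le\sigma(-y)+\sqrt{\ell\,I(y)} .
\end{equation}

We average \eqref{e:deficit} with respect to the uniform probability measure $\mu$ on $W_N$. By H\"older's inequality, the average of $\sigma(-y)$ is at most $N^{-1/\alpha}\|\sigma\|_\alpha$. Define $\alpha'\in(1,2)$ by $1/\alpha+2/\alpha+1/\alpha'=2$. By Young's convolution inequality,
\[ \sum_y\mu(y)I(y)\le C\|\sigma\|_\alpha\,\|\sigma^2\|_{\alpha/2}\,\|\mu\|_{\alpha'}=C\|\sigma\|_\alpha^3\,N^{1-3/\alpha}. \]
By \eqref{e:sigma} and concavity of the square root, the average of the right-hand side of \eqref{e:deficit} is at most $C\ell N^{-1/\alpha}+C\ell^2N^{(1-3/\alpha)/2}$. Since $\alpha<3$, this is at most $1/2$ when $C_2$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:half}]
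Let $N=\lceil C_2\ell^{C_2}\rceil$, with $\ell$ as in Lemma \ref{l:avoid}. By \eqref{e:chi}, $N\le(\log L)^C<L$ for $p$ close to $p_c$. For the vertex $y$ provided by Lemma \ref{l:avoid}, Lemmas \ref{l:face} and \ref{l:glue} give
\[ cL^2\le h^2\le2G(y)\le CN^{5d}\chi. \qedhere \]
\end{proof}

\section{Proof of the main results}\label{s:main}
In this section we deduce the remaining statements of the introduction. For all but the last, we bound the capacity of the cluster from below and apply Proposition \ref{p:cap}.

\subsection{Proof of Theorem \ref{t:vol}}
Let $\Sigma=\sum_{x:\tau(x)\ge s}\tau(x)^{3/2}$, which we may assume is finite, and let $\ell=\log(3n)$. Let $J$ be the set of numbers in $[s,1]$ of the form $2^js$ with $j\in\Z$, so that $|J|\le C\ell$. For $u\in J$ put $S_u=\{x:\tau(x)\ge u\}$. Then $|S_u|\le u^{-3/2}\Sigma$, and for every $x$,
\[ \sum_{y\in S_u}\tau(x-y)\le u|S_u|+\sum_{w\in S_u}\tau(w)\le2u^{-1/2}\Sigma . \]
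By \eqref{e:second}, $z(S_u)\le2\Sigma/u$. By \eqref{e:tail} and a union bound, with $\P_{p_c}$-probability at least $1-e^{-\ell}$ we have
\begin{equation}\label{e:good}
Z_{x+S_u}\le C\ell\Sigma/u\quad\text{for all }x\in\Lambda_{2Rn}\text{ and }u\in J .
\end{equation}
Suppose that \eqref{e:good} holds and that $n\le|\Cl|\le2n$. Since $\tau\le s+\sum_{u\in J}2u\id_{S_u}$, every $x\in\Cl$ satisfies
\[ \sum_{y\in\Cl}\tau(y-x)\le2ns+\sum_{u\in J}2u\,Z_{x+S_u}\le2ns+C\ell^2\Sigma . \]
Taking $\Gamma=\Cl$ in the definition of the capacity gives
\begin{equation}\label{e:caplow}
\Cp(\Cl)^{-1}\le C\ell^2(s+\Sigma/n).
\end{equation}

If $\P_{p_c}[n\le|\Cl|\le2n]\le2e^{-\ell}$, then \eqref{e:vol1} holds because $s\ge1/n$. Otherwise, by Proposition~\ref{p:cap}, some configuration satisfies both \eqref{e:caplow} and $\Cp(\Cl)<C_0\ell^5\zeta(n)^{-2}$. Hence $\zeta(n)^2\le C\ell^7(s+\Sigma/n)$, which again implies \eqref{e:vol1}.

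For \eqref{e:vol2} take $s=n^{-2/(2q-1)}\in[1/n,1]$. Then
\[ \Sigma/n\le n^{-1}s^{3/2-q}\sum_x\tau(x)^q=s\sum_x\tau(x)^q, \]
and so $\P_{p_c}[n\le|\Cl|\le2n]\le C(\log n)^{7/2}n^{-1/(2q-1)}$. Summing this over $n,2n,4n,\dots$ gives the required bound for $\P_{p_c}[n\le|\Cl|<\infty]$. Finally, uniqueness of the infinite cluster \cite{akn87} and Harris--FKG give $\P_{p_c}[|\Cl|=\infty]^2\le\inf_x\tau(x)=0$. \qed

\subsection{Proof of Theorem \ref{t:arm}}
Constants may now depend on $c_0$ and $a$, and we may assume that $r$ is large. Let $k=\lfloor r/(2R)\rfloor$. If $\Cl\not\subset\Lambda_r$, then for each $1\le j\le k$ the cluster contains a vertex $x^j$ with $(2j-1)R<|x^j|\le2jR$. These vertices satisfy $|x^i-x^j|\ge|i-j|$, so $\Gamma=\{x^1,\dots,x^k\}$ has
\[ \|\Gamma\|\le1+2c_0\sum_{i\le k}i^{-a}\le Cr^{1-a}\log r . \]
Thus, for finite $\Cl$,
\begin{equation}\label{e:path}
\Cl\not\subset\Lambda_r\quad\Longrightarrow\quad\Cp(\Cl)\ge c_3r^a/\log r .
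\end{equation}

Let $\eps=A(\log r)^3r^{-a/2}$, where $A\ge1$ is a constant to be chosen. We may assume $\eps\le1$. By \eqref{e:vol2} with $q=2d/a$, the tail $\zeta$ decays polynomially. So there is a largest $n\ge1$ with $\zeta(n)\ge\eps$. Since $\eps\ge1/r$, we have $3n\le r^{C_3}$ for some $C_3\ge1$ that does not depend on $A$. Take $\ell=C_3\log r$. Then
\[ C_0\ell^5\zeta(n)^{-2}\le C_0C_3^5A^{-2}\,r^a/\log r\le c_3r^a/\log r \]
once $A$ is large enough. By \eqref{e:path}, Proposition \ref{p:cap} and the maximality of $n$,
\[ \pi(r)\le\zeta(2n+1)+e^{-\ell}\le2\eps . \]
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{c:span}}
Let $a=d-2+\eta\in(0,1]$. By Theorem \ref{t:hs}(ii), $\delta=(2d-a)/a\ge2$. Fix $\eps\in(0,1)$, and for $r'\ge r$ put $n=\lceil(r')^{d-a/2-\eps}\rceil$. Then, for large $r'$,
\[ \zeta(n)^{-2}=(r')^{a-2\eps/\delta+o(1)}\quad\text{and}\quad\zeta(n)/n\le(r')^{-d+2\eps}. \]
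By \eqref{e:path}, applied with each exponent in $(0,a)$, a finite cluster of diameter at least $r'$ has capacity at least $(r')^{a-o(1)}$. Proposition \ref{p:cap} with $\ell=2d\log r'$ therefore gives
\[ \P_{p_c}[\mathrm{diam}(\Cl)\ge r',\ |\Cl|\le n]\le(r')^{-2d} \]
for large $r'$. A cluster that meets $\Lambda_r$ and has diameter in $[r',2r')$ is contained in $\Lambda_{3r'}$. The expected number of such clusters is thus at most
\[ |\Lambda_{3r'}|\,\E_{p_c}\big[|\Cl|^{-1}\id_{\mathrm{diam}(\Cl)\ge r'}\big]\le C(r')^d\big(\zeta(n)/n+(r')^{-2d}\big)\le C(r')^{2\eps}. \]
Sum this over $r'=r,2r,4r,\dots$ up to $r^{3d/a}$. The expected number of clusters of larger diameter that meet $\Lambda_r$ is at most $|\Lambda_r|\,\pi(r^{3d/a}/3)$, which tends to $0$ because $\rho=2/a$. The total is $O(r^{6d\eps/a})$, and $\eps$ was arbitrary. \qed

\subsection{Proof of Proposition \ref{p:dim}}
Suppose that $\sum_x\tau(x)^q<\infty$ for some $q<3/2$. Increasing $q$ if necessary, we may assume \eqref{a:q}. By Proposition \ref{p:half} and \eqref{e:chi},
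\[ L^2\le C(\log L)^CL^{d(1-1/q)} \]
for all $p<p_c$ close to $p_c$. Since $L\to\infty$ as $p\uparrow p_c$, this forces $2\le d(1-1/q)<d/3$. Hence $d>6$. \qed

\end{document}
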